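\documentclass[11pt]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathds{E}}
\newcommand{\PP}{\mathds{P}}
\newcommand{\Z}{\mathds{Z}}
\newcommand{\1}{\mathds{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\tn}[1]{[\![#1]\!]}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\title{A Ray-Knight theorem for the ``true'' self-avoiding walk in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

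\begin{document}

\begin{abstract}
The ``true'' self-avoiding walk, proposed by Amit, Parisi and Peliti in 1983, is a random walk repelled by its own local time. On the line it is understood through Ray-Knight theorems. We prove such a theorem in the critical dimension two, for the continuous-time walk started from its stationary Gaussian profile. We first show that, for any strength of the repulsion, the mean range at time $t$ has order $t/\sqrt{\log t}$ and the local time at the origin has order $\sqrt{\log t}$, with Gaussian tails. In particular the exponential law of Erd\H{o}s and Taylor fails. When the repulsion tends to zero, however slowly, we identify the joint limit of the local times at finitely many points. It is an explicit diffusion indexed by a tree of logarithmic scales, which interpolates between the squared Bessel process of classical Ray-Knight theory and the Brownian lines of the true self-repelling motion.
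\end{abstract}

\maketitle

\section{Introduction}

The \emph{``true'' self-avoiding walk} of Amit, Parisi and Peliti \cite{APP} is a nearest-neighbor walk on $\Z^d$ which prefers the sites where it has spent little time. Its mean square displacement was predicted to have order $t^{4/3}$ if $d=1$ and order $t$ if $d\geq3$, with a logarithmic correction if $d=2$. In dimension one the main tool is the Ray-Knight method: at a suitable random time, the local time is a Markov process in the space variable. T\'oth \cite{Toth} applied it to the walk with bond repulsion, and T\'oth and Vet\H{o} \cite{TVe} to the continuous-time walk with site repulsion. The limiting profiles are the coalescing Brownian \emph{lines} from which T\'oth and Werner \cite{TW} built the true self-repelling motion. Kosygina and Peterson \cite{KP} proved that T\'oth's walk converges to this motion, and Mar\^ech\'e \cite{M} constructed the motion above a general initial profile, or \emph{barrier}.

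In higher dimension this Markov property is lost. What remains is an explicit stationary law for the profile seen from the walker, a Gaussian free field in the simplest case, which plays the role of the Brownian barrier. Horv\'ath, T\'oth and Vet\H{o} \cite{HTV} used it to prove central limit theorems when $d\geq3$. For the self-repelling Brownian polymer, the continuous-space version of the walk, T\'oth and Valk\'o \cite{TVa} bounded the planar mean square displacement between $t\log\log t$ and $t\log t$ in the sense of Laplace transforms, and conjectured the order $t\sqrt{\log t}$. Cannizzaro and Giles \cite{CG} proved an invariance principle supporting this conjecture, for a repulsion of strength of order $1/\log t$.

However, these planar results do not describe the local time at a point, although it is the quantity which drives the walk. For simple random walk, the range has order $t/\log t$ \cite{DE}, and the local time at the origin, divided by $\log t$, is asymptotically exponential \cite{ET}. Since the planar self-avoiding walk looks Brownian at any given large scale, one could expect the same laws with different powers of the logarithm. This is not the case. The local time at a point is built by all the scales between $1$ and $\sqrt t$, and the small memory effects present at these scales add up.

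In this paper we show that the accumulated memory is one-dimensional. Observed on a logarithmic scale around finitely many points, the planar walk behaves as a self-repelling motion on a tree, whose barrier is given by the circle averages of the free field. For any strength of the repulsion, we obtain the order of the mean range and of the local time, and we rule out the exponential law (Theorem \ref{thm_order}). For a repulsion tending to zero arbitrarily slowly, we prove a Ray-Knight theorem (Theorem \ref{thm_RK}), which gives the law replacing that of Erd\H{o}s and Taylor (Corollary \ref{cor_ET}). To our knowledge, these are the first limit laws for the local times of the planar walk. What is left open is stated in Remark \ref{rem_limits}.

The proof tests the resolvent equation against explicit functions. The use of a chaos expansion for this purpose goes back to \cite{LQSY,Yau}. Test functions built by repeatedly applying a creation operator and a renormalized inverse Laplacian appear in \cite{CGT,CG,CMT}, and scale-by-scale correctors for a related diffusion in \cite{CMOW}. A specific difficulty of self-repulsion, which is related to the ``nuisance region'' of \cite{CG}, is that a new frequency can almost cancel the frequency of the walker. We choose a kernel with an exact antisymmetry which removes these resonances, except for those of the function we started from. The latter do not disappear: they form the generator of the one-dimensional motion. This motion is a version, on a tree and with variable diffusivity, of the one-dimensional polymer of Giles and Gr\"afner \cite{GG} (see also \cite{NRW}), but we use no result about that process.

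The definitions and results are in Section \ref{sec_def}. Section \ref{sec_tools} collects facts about the generator and about Wiener chaos. In Section \ref{sec_dress} we eliminate the small scales, and in Section \ref{sec_order} we deduce Theorem \ref{thm_order}. Section \ref{sec_tree} studies the walk on a tree, and Section \ref{sec_RK} proves Theorem \ref{thm_RK}.

\section{Definitions and results}\label{sec_def}

We introduce the walk in Section \ref{sec_walk}, with the results which hold for any repulsion. The limiting lines and the Ray-Knight theorem are in Section \ref{sec_lines}.

\subsection{The walk}\label{sec_walk}

Fix an even continuous function $s$ with $|u|/2\leq s(u)\leq K_0(1+|u|)$ for some constant $K_0$. For $\gamma>0$, set
\[
 w(u)=\gamma+s(u)+u/2 .
\]
Let $\pi$ be the law of the Gaussian free field on $\Z^2$ modulo constants, with formal density proportional to $\exp(-\frac12\sum_{\{x,y\}}(\varphi(x)-\varphi(y))^2)$, the sum being over edges.

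\begin{definition}
The \emph{stationary ``true'' self-avoiding walk} $(X_t)_{t\geq0}$ is defined as follows. Let $X_0=0$ and let $\varphi_0$ have law $\pi$. Set $\ell_t(x)=\int_0^t\1_{\{X_u=x\}}\dd u$ and $\varphi_t=\varphi_0+\ell_t$. At time $t$ the walk jumps to each neighbor $y$ of $X_t$ at rate $w(\varphi_t(X_t)-\varphi_t(y))$. Its \emph{range} is $R_t=\{X_u : u\leq t\}$.
\end{definition}

This is the model of \cite{HTV} in the case of a Gaussian stationary profile. Large $\gamma$ means weak repulsion: rescaling time and $\varphi$ turns the rates $1+\beta u_+$ into $\gamma+u_+$ with $\gamma=\beta^{-1/2}$. The regime of \cite{CG} corresponds to $\gamma^2$ of order $\log t$.

\begin{theorem}\label{thm_order}
For any $\gamma>0$ there exist $c,C\in(0,+\infty)$ so that the following holds.
\begin{itemize}
\item For $t$ large enough, $c\,t/\sqrt{\log t}\leq\E|R_t|\leq C\,t/\sqrt{\log t}$.
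\item For any $a>0$, $\limsup_{t\to\infty}\PP(\ell_t(0)\leq a\sqrt{\log t})\leq Ca$.
\item For any $a>0$, $\limsup_{t\to\infty}\PP(\ell_t(0)\geq a\sqrt{\log t})\leq Ce^{-ca^2}$.
\end{itemize}
In particular $\ell_t(0)/\sqrt{\log t}$ is tight in $(0,+\infty)$, and none of its subsequential limits is exponential.
\end{theorem}

\subsection{The Ray-Knight theorem}\label{sec_lines}

Let $x_1=0,x_2,\dots,x_k$ be points of $\Z^2$ depending on $t$, so that $|x_i-x_j|=t^{\alpha_{ij}/2+o(1)}$ with $\alpha_{ij}\in(0,1)$ for $i\neq j$. Let $\mathds{T}$ be the tree obtained from $\{1,\dots,k\}\times[0,1]$ by identifying $(i,\rho)$ and $(j,\rho)$ when $\rho\geq\alpha_{ij}$. We call $\rho$ the \emph{height}. The point $(i,0)$ is the \emph{leaf} $i$, and the point of height $1$ is the \emph{root} $o$.

\begin{definition}\label{def_line}
The \emph{line starting from $a>0$} is the continuous process $(Y(\xi))_{\xi\in\mathds{T}}$, with law $\PP_a$, which equals $a$ at the leaf $1$ and satisfies the following. Along each injective path issued from this leaf, parametrized by length, it solves
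\begin{equation}\label{eq_sde}
 \dd Y=\sqrt{2\big(1-e^{-Y/\sqrt\rho}\big)}\,\dd B,
\end{equation}
where $\rho$ is the current height, and it is absorbed at $0$. After a branch point, the different branches are driven by independent Brownian motions.
\end{definition}

By the Yamada-Watanabe theorem, \eqref{eq_sde} has a unique solution, which is non-decreasing in $a$. The height $0$ causes no difficulty, since the coefficient is bounded, and is uniformly Lipschitz in $Y$ on $[a/2,+\infty)$. We set
\[
 l_t=\frac{\log t}{4\pi},\qquad T_a=\inf\{u\geq0 : \ell_u(0)\geq a\sqrt{l_t}\}.
\]

\begin{theorem}[Ray-Knight theorem]\label{thm_RK}
Assume that $\gamma=\gamma_t\to+\infty$ and $\gamma_t^2=o(\log t)$. For any $a>0$ and any bounded continuous function $F$ on $\mathds{R}^k$,
\[
 \E\Big[F\Big(\frac{\ell_{T_a}(x_1)}{\sqrt{l_t}},\dots,\frac{\ell_{T_a}(x_k)}{\sqrt{l_t}}\Big);\,T_a\leq t\Big]\underset{t\to\infty}{\longrightarrow}\E_a\big[F(Y(1),\dots,Y(k));\,Y(o)=0\big].
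\]
\end{theorem}

\begin{corollary}\label{cor_ET}
Let $H(a)$ be the probability that the solution of \eqref{eq_sde} on $\rho\in[0,1]$, started from $a$ at $\rho=0$, hits $0$. Then $H(a)\leq e^{-a^2/4}$, and under the assumptions of Theorem \ref{thm_RK}, $\PP(\ell_t(0)\geq a\sqrt{l_t})\to H(a)$. For $\gamma$ not depending on $t$,
\[
 \lim_{\gamma\to\infty}\limsup_{t\to\infty}\big|\PP(\ell_t(0)\geq a\sqrt{l_t})-H(a)\big|=0 .
\]
\end{corollary}

The bound on $H$ holds because $Y$ is a martingale with quadratic variation at most $2$. The convergence is the case $k=1$ of Theorem \ref{thm_RK}, and the last claim follows because $\gamma_t$ may grow arbitrarily slowly.

\begin{remark}
For $Y\ll\sqrt\rho$, \eqref{eq_sde} is the squared Bessel equation of the classical Ray-Knight theorem, for a diffusion with diffusivity $\sqrt\rho$. For $Y\gg\sqrt\rho$ it describes the gap between two independent Brownian motions, that is between a line of the true self-repelling motion and a Brownian barrier.
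\end{remark}

\begin{remark}\label{rem_limits}
We expect Theorem \ref{thm_RK} to hold for every fixed $\gamma$, but we do not prove this. For fixed $\gamma$ the error term in \eqref{eq_eff} below is comparable to the main term, which is enough only for Theorem \ref{thm_order}. Also, all our arguments use the stationary profile, and say nothing about the case $\varphi_0=0$.
\end{remark}

\section{The generator and Wiener chaos}\label{sec_tools}

This section contains the tools used in the sequel. Section \ref{sec_gen} is standard (compare with \cite{HTV}), and we include short proofs.

Constants $C$, and those implied by $O(\cdot)$, depend only on $K_0$, $\min(\gamma,1)$, $k$ and the parameters shown as subscripts. We work in $L^2(\pi\otimes\text{counting measure})$, whose elements we see as random functions $f$ on $\Z^2$. We use $\la\cdot,\cdot\ra$ and $\|\cdot\|$ both for this space and for $L^2(\pi)$, and write $\|\nabla f\|^2=\sum_{\{x,y\}}\|f(x)-f(y)\|^2$. The lattice Laplacian is $\Delta$, and $\1_x$ is the indicator of $x$. We say $f$ has \emph{degree at most $n$} if all the $f(x)$ are in the sum of the Wiener chaoses of order at most $n$.

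\subsection{The generator}\label{sec_gen}

For neighbors $x,y$, multiplication by $\varphi(x)-\varphi(y)$ is the sum $a^*_{xy}+a_{xy}$ of a creation and an annihilation operator, and $\sum_{y\sim x}a_{xy}=\partial/\partial\varphi(x)$. Hence the generator of $(\varphi_t,X_t)$ acts on polynomials as $\G=S+A$, with $A=A_++A_-$ and
\begin{gather*}
 Sf(x)=\sum_{y\sim x}\big(\gamma+s(\varphi(x)-\varphi(y))\big)(f(y)-f(x)),\\
 A_+f(x)=\frac12\sum_{y\sim x}a^*_{xy}(f(y)-f(x)),\qquad A_-f(x)=\frac12\sum_{y\sim x}a_{xy}(f(x)+f(y)).
\end{gather*}
Summation by parts gives $A_-=-A_+^*$.

\begin{lemma}\label{lem_gen}
The mean number of jumps before time $t$ is at most $C(1+\gamma)t$. The measure $\pi\otimes\text{counting}$ is invariant, and the adjoint semigroup is obtained by conjugating with $\varphi\mapsto-\varphi$. Square integrable functions of finite degree are in the domain of $\G$. Any $v$ in the domain of $\G^*$ satisfies $\gamma\|\nabla v\|^2\leq\la v,-\G^*v\ra$.
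\end{lemma}

\begin{proof}
Consider a trajectory on $[0,t]$ with finitely many jumps and local time $\ell$. We compare its density in the initial field $\varphi$ with that of the reversed trajectory in the initial field $-\varphi-\ell$. The factors coming from jumps are equal. Since $w(u)-w(-u)=u$, the factor coming from holding times is multiplied by
\[
 \exp\Big(\int_0^t\sum_{y\sim X_u}(\varphi_u(X_u)-\varphi_u(y))\dd u\Big)=\exp\Big(\sum\nabla\varphi\,\nabla\ell+\frac12\sum(\nabla\ell)^2\Big),
\]
which is compensated by the Cameron-Martin density. This identifies the adjoint of the process killed at explosion, and shows the measure is sub-invariant. By translation invariance, the mean jump rate at any time is then at most its initial value. So there is no explosion, and the measure is invariant.

Finitely supported cylinder polynomials are in the domain by Dynkin's formula. Since $S+A$ is bounded on functions of degree at most $n$, all of these are in the domain. Finally, $\la v,-\G^*v\ra$ is the limit as $t\to0$ of $1/(2t)$ times the stationary mean square increment of $v$ along the adjoint process. We keep only the trajectories with one jump and apply Fatou's lemma, using that shifts of $\varphi$ at finitely many sites are continuous in probability.
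\end{proof}

\subsection{Kernels}

Frequencies belong to the torus $(\mathds{R}/2\pi\Z)^2$, with normalized Lebesgue measure $\dd p$. We denote by $|p|$ the distance to $0$, and set $\omega(p)^2=\sum_{j=1}^22(1-\cos p^{(j)})$. With $W$ a white noise on the torus, $\varphi(x)-\varphi(y)=\int(e^{iq\cdot x}-e^{iq\cdot y})\omega(q)^{-1}W(\dd q)$. A function in the $n$-th chaos can be written
\[
 f(x)=\int e^{ip\cdot x}\hat f(p;q_1,\dots,q_n):\!W(\dd q_1)\cdots W(\dd q_n)\!:\dd p .
\]
We do not require the \emph{kernel} $\hat f$ to be symmetric, and write $|f|_2$ for its $L^2$ norm. Functions of $p$ act as Fourier multipliers. For a function $K(q,p)$, let $B_Kf$ have kernel
\[
 \widehat{B_Kf}(p+q;q_1,\dots,q_n,q)=K(q,p)\hat f(p;q_1,\dots,q_n).
\]
A direct computation gives $A_+=B_J$, where
\begin{equation}\label{eq_J}
 J(q,p)=\frac{\omega(p+q)^2-\omega(p)^2-\omega(q)^2}{2\omega(q)}=\frac4{\omega(q)}\sum_{j=1}^2\sin\frac{p^{(j)}}2\sin\frac{q^{(j)}}2\cos\frac{p^{(j)}+q^{(j)}}2 .
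\end{equation}
In particular $|J(q,p)|\leq\omega(p)$. By duality, the kernel of $A_-f$ at frequency $p$ is
\begin{equation}\label{eq_Aminus}
 -\sum_{j=1}^n\int J(q_j,p)\hat f(p+q_j;q_1,\dots,q_n)\,\dd q_j .
\end{equation}
The Cauchy-Schwarz inequality yields the following rule:
\begin{equation}\label{eq_overlap}
 \|f\|^2\leq M|f|_2^2\quad\text{if, for each $p$, any set of $n$ points has at most $M$ orderings at which $\hat f(p;\cdot)\neq0$.}
\end{equation}

To apply it we need a counting lemma. We call $(q_1,\dots,q_m)$ a \emph{chain ending at $P$} if the frequencies $p_i=P-q_{i+1}-\dots-q_m$ satisfy $|p_{i-1}|\leq|q_i|/5$ for $1\leq i\leq m$. In a chain, $\frac56|p_i|\leq|q_i|\leq\frac54|p_i|$ and $|q_{i+1}|\geq4|q_i|$.

\begin{lemma}\label{lem_chain}
A set of $m+n$ nonzero frequencies contains at most $2^n$ chains of length $m$ ending at $P$.
\end{lemma}

\begin{proof}
We use induction on $m$. Assume $b$ points $q$ of the set satisfy $|P-q|\leq|q|/5$. They are the candidates for $q_m$, and have norm at least $\frac56|P|$. The other terms of a chain have norm at most $\frac5{16}|P|$, so the $b-1$ rejected candidates remain unused. The number of chains is thus at most $b\,2^{n-b+1}\leq2^n$.
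\end{proof}

A random variable is \emph{$n$-sparse} if its kernels vanish whenever a dyadic shell $\{2^{-i}\leq|q|<2^{1-i}\}$ contains more than $n$ of the variables. Its degree is not restricted.

\begin{lemma}\label{lem_sparse}
If $h$ is $n$-sparse, then $\|a_{xy}h\|+\|a^*_{xy}h\|+\|s(\varphi(x)-\varphi(y))h\|\leq C_n\|h\|$.
\end{lemma}

\begin{proof}
The kernel of $\varphi(x)-\varphi(y)$ is bounded by $1$. So the $i$-th shell contributes at most $C2^{-i}\sqrt n\|h\|$ to $\|a_{xy}h\|$. We conclude with $\|a_{xy}^*h\|^2\leq\|a_{xy}h\|^2+\|h\|^2$ and the bound on $s$.
\end{proof}

\section{Elimination of the small scales}\label{sec_dress}

In this section we show that, for functions of bounded degree, the small scales only replace $\gamma$ by a diffusivity which depends on the frequency. We construct the test functions in Section \ref{sec_test} and insert them in the resolvent equation in Section \ref{sec_eff}.

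Let $\lambda>0$ be small. Let $\Gamma=\max(\gamma,\Gamma_0)$, where $\Gamma_0$ is a large absolute constant. We set
\[
 l=\frac{\log(1/\lambda)}{4\pi},\quad|p|_\lambda=\max(|p|,\sqrt\lambda),\quad L(p)=\frac{\log_+(1/|p|_\lambda)}{2\pi},\quad D(p)=\sqrt{\Gamma^2+L(p)},\quad\sigma=D\omega^2,
\]
so that $L$ ranges from $0$ to $l$. We use the norms
\[
 \|f\|_\sigma^2=\la f,\sigma f\ra,\qquad\|f\|_*^2=\la f,(\lambda+\sigma)^{-1}f\ra,\qquad\|f\|_{-1}^2=\la f,(\lambda+\omega^2)^{-1}f\ra .
\]
The \emph{resonant part} of $A_+$ is $A_+^\flat=B_{J^\flat}$, where $J^\flat(q,p)=J(q,p)\1_{\{|p+q|\leq|p|/100\}}$.

\subsection{Test functions}\label{sec_test}

Let $\chi$ be smooth and non-decreasing, equal to $0$ on $[0,10]$ and to $1$ on $[20,+\infty)$. Taking representatives in $[-\pi,\pi)^2$, we define
\begin{equation}\label{eq_K}
 K(q,p)=\frac{G_p(q+p/2)}{\omega(p+q)},\qquad G_p(a)=\chi\Big(\frac{|a|}{|p|_\lambda}\Big)\chi\Big(\frac1{|a|}\Big)\frac{a\cdot p}{D(a)|a|^2},
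\end{equation}
and we write $B=B_K$. For $|q|\gg|p|_\lambda$, the kernel $K(q,p)$ approximates $J(q,p)/\sigma(p+q)$. The point of this particular approximation is that $G_p$ is exactly odd.

\begin{proposition}\label{prop_dress}
Let $\Phi$ have degree at most $n$, and let $\Psi=\sum_{m\geq0}B^m\Phi$. The sum is finite, the $\Psi(x)$ are $(n+1)$-sparse, and
\begin{equation}\label{eq_dress}
 (\Gamma\Delta+A)\Psi=-\sigma\Phi+A_+^\flat\Phi+A_-\Phi+\Xi,
\end{equation}
where
\[
 \|\nabla\Psi\|+\sqrt\lambda\,\|\Psi-\Phi\|+\Gamma\sup_x\|\Psi(x)-\Phi(x)\|+\|\Xi\|_{-1}\leq C_n\Gamma^{-1/2}\|\Phi\|_\sigma .
\]
If $\Phi$ is deterministic, then $\|\nabla\Psi\|^2\leq2\|\Phi\|_\sigma^2/\Gamma$.
\end{proposition}

\begin{proof}
The idea is that the creation of a high frequency in $B^m\Phi$ is cancelled by the annihilation of the highest frequency in $B^{m+2}\Phi$, together with $\Gamma\Delta B^{m+1}\Phi$. All other terms are bounded by the gradient of $\Psi$.

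We may assume $\Phi$ is in the $n$-th chaos, with a symmetric kernel. We call its $n$ variables the \emph{spectators}. The kernel of $B^m\Phi$ at frequency $p_m$ is $\hat\Phi(p_0;\cdot)\prod_{i=1}^mK(q_i,p_{i-1})$, where $p_i=p_{i-1}+q_i$. On its support $|q_i|\geq9.5|p_{i-1}|_\lambda$ and $|p_i|\geq8.5|p_{i-1}|_\lambda$. This shows that the sum is finite and sparse, and that $(q_1,\dots,q_m)$ is a chain ending at $p_m$. It also shows that deleting $q_j$ leaves a chain ending at $p_m-q_j$.

\emph{The gradient.} Let $a=q+p/2$. When $10|p|_\lambda\leq|a|\leq1/10$, \eqref{eq_J} and \eqref{eq_K} give
\begin{equation}\label{eq_taylor}
 J(q,p)=\frac{a\cdot p}{|a|}+O(e),\quad\sigma(p+q)K(q,p)=\chi\Big(\frac{|a|}{|p|_\lambda}\Big)\chi\Big(\frac1{|a|}\Big)\frac{a\cdot p}{|a|}+O(e),\quad e=\frac{|p|^2}{|a|}+|p||a|^2 .
\end{equation}
In polar coordinates, $\dd a/|a|^2$ is $\dd L$ times the uniform law of the angle. Moreover $\frac12\int_0^{L(p)}(\Gamma^2+L)^{-1/2}\dd L=D(p)-\Gamma$. Therefore
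\begin{equation}\label{eq_self}
 \int J(q,p)K(q,p)\dd q\quad\text{and}\quad\int\sigma(p+q)K(q,p)^2\dd q\quad\text{both equal}\quad\sigma(p)-\Gamma\omega(p)^2+O(\omega(p)^2/\Gamma).
\end{equation}
If $\Gamma_0$ is large, the second integral is at most $\sigma(p)-\Gamma\omega(p)^2/2$. This means that $\frac\Gamma2|\omega B^m\Phi|_2^2\leq|\sqrt\sigma B^m\Phi|_2^2-|\sqrt\sigma B^{m+1}\Phi|_2^2$, so
\[
 N:=\sum_{m\geq0}|\omega B^m\Phi|_2^2\leq2\|\Phi\|_\sigma^2/\Gamma .
\]
By \eqref{eq_overlap} and Lemma \ref{lem_chain}, $\|\nabla\Psi\|^2\leq n!\,2^nN$. The bound on $\sqrt\lambda\|\Psi-\Phi\|$ follows, since $|p_m|\geq\sqrt\lambda$ for $m\geq1$.

\emph{Decomposition of $\Xi$.} Write $J(q,p)=\sigma(p+q)K(q,p)+J^\flat(q,p)+J^\sharp(q,p)$. For $m\geq1$, the term of $A_-B^m\Phi$ in which $q_m$ is integrated is $B^{m-1}\Phi$ multiplied by $-\int JK\dd q$. Let $A'_-B^m\Phi$ be the sum of the other terms. Summing over $m$ and using \eqref{eq_self}, we obtain \eqref{eq_dress} with
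\[
 \Xi=O(\omega^2/\Gamma)\Psi+B_{J^\sharp}\Psi+A_+^\flat B\Psi+\sum_{m\geq1}A'_-B^m\Phi .
\]
We show that each of these four terms has $\|\cdot\|_{-1}^2\leq C_nN$. This is clear for the first one. In the others, different values of $m$ give orthogonal contributions, so we fix $m$.

\emph{Non-resonant creation.} We always have $|J^\sharp|\leq C|p|$, and \eqref{eq_taylor} gives $J^\sharp=O(|p|^2/|q|+|p||q|^2)$ when $40|p|_\lambda\leq|q|\leq1/40$. On the support of $J^\sharp$, the new frequency $P=p+q$ satisfies $|P|\geq|p|/100$, hence $|q|\leq101|P|$. Let $J_i^\sharp$, $i\geq-7$, be the restriction of $J^\sharp$ to $2^{-i-1}<|q|/|P|_\lambda\leq2^{-i}$. These bounds give
\[
 \int\frac{J_i^\sharp(q,p)^2}{\lambda+\omega(p+q)^2}\dd q\leq C4^{-i}\omega(p)^2 .
\]
Given $P$ and the set of variables of $B_{J_i^\sharp}B^m\Phi$, sparseness leaves at most $C_n$ choices for $q$. Lemma \ref{lem_chain} then leaves at most $C_n$ orderings of the other variables. By \eqref{eq_overlap}, $\|B_{J_i^\sharp}B^m\Phi\|_{-1}\leq C_n2^{-i}|\omega B^m\Phi|_2$, which we sum over $i$.

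\emph{Resonant creation.} The operator $A_+^\flat B$ adds two variables $q,q'$. It sends the frequency $p$ to $z=p+q+q'$, with the factor
\[
 F(q,q')=K(q,p)J(q',p+q)\1_{\{|z|\leq|p+q|/100\}} .
\]
Set $a=q+p/2$ and $b=q'+p/2$, so that $a+b=z$. By \eqref{eq_J}, $J(q',p+q)=-\omega(p+q)+O(|z|)$ on the support of $F$. If $|z|\leq|a|/200$, we deduce
\[
 F(q,q')+F(q',q)=-G_p(a)-G_p(b)+O\Big(\frac{|z||p|}{D(a)|a|^2}\Big)=O\Big(\frac{|z||p|}{D(a)|a|^2}\Big),
\]
because $G_p(b)=-G_p(a-z)$ and $|\nabla G_p(a)|\leq C|p|/(D(a)|a|^2)$. If $|z|>|a|/200$, the same bound holds for each term separately. We may replace $F$ by its symmetrization $F_s$, which vanishes unless $|z|\leq|a|/50$ and $9|p|_\lambda\leq|a|\leq1/9$. Consequently
\[
 \iint\frac{F_s^2}{\omega(z)^2}\dd q\,\dd q'\leq C\int_{9|p|_\lambda\leq|a|\leq1/9}\frac{|p|^2\,\dd a}{D(a)^2|a|^2}\leq C\omega(p)^2+C\int\omega(p+q)^2K(q,p)^2\dd q .
\]
The variables consist of a chain and $n+2$ other points, so at most $C_n$ pairs of them have norms within a factor $2$. The pair $(q,q')$ is one of these. By Lemma \ref{lem_chain} and \eqref{eq_overlap}, $\|A_+^\flat B^{m+1}\Phi\|_{-1}^2\leq C_n(|\omega B^m\Phi|_2^2+|\omega B^{m+1}\Phi|_2^2)$.

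\emph{Annihilation.} In \eqref{eq_Aminus}, the factor $|J(q_j,p)|\leq\omega(p)$ cancels the weight of $\|\cdot\|_{-1}$. Suppose first that we integrate $q_j$, with $j<m$. It lies in a ball of radius $4^{j-m}|q_m|$, we have $|q_m|\leq C\omega(p_m)$, and the other $q_i$ form a chain. By the Cauchy-Schwarz inequality, Lemma \ref{lem_chain} and \eqref{eq_overlap}, the norm of this term is at most $C_n4^{j-m}|\omega B^m\Phi|_2$, which we sum over $j$.

Suppose now that we integrate a spectator. The outgoing frequency and the other variables being fixed, this amounts to integrating over $p_0$, with $|p_0|\leq|q_1|$. Since $\int_{|p_0|\leq|q_1|}\dd p_0/|p_0|\leq C|q_1|$,
\[
 \Big(\int|\hat\Phi|\prod_i|K(q_i,p_{i-1})|\,\dd p_0\Big)^2\leq C\int|\hat\Phi|^2\,|p_0||q_1|\prod_iK(q_i,p_{i-1})^2\,\dd p_0 .
\]
We integrate over the remaining variables, using $\int K^2\dd q\leq C/\Gamma^2$ and $\int K^2|q|\dd q\leq C|p|/\Gamma^2$. As the $|q_i|$ increase, \eqref{eq_overlap} holds with $M=(m+n)^n$. The squared norm of this term is thus at most $C(m+n)^n(C/\Gamma^2)^m\|\nabla\Phi\|^2$. If $\Gamma_0$ is large, the sum over $m\geq1$ is at most $C_n\Gamma^{-2}\|\nabla\Phi\|^2\leq C_n\Gamma^{-2}N$. This completes the bound on $\Xi$.

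Finally, the kernel of $B^m\Phi(x)$ is also an integral over $p_0$. The last computation therefore gives $\|\Psi(x)-\Phi(x)\|^2\leq C_n\Gamma^{-2}N$ as well.
\end{proof}

\subsection{The effective equation}\label{sec_eff}

Let $\theta_1>0$ and $\theta_2,\dots,\theta_k\geq0$. We assume that $k=1$ or that all the $\theta_i$ are at most $1$. We define
\[
 v=\theta_1\Big(\lambda+\sum_i\theta_i\1_{x_i}-\G^*\Big)^{-1}\1_0,\qquad b_i=\theta_i(\1_{\{i=1\}}-v(x_i)),\qquad\En=\E b_1 .
\]
The Feynman-Kac formula gives $0\leq v\leq1$ and, for bounded $F$,
\begin{equation}\label{eq_FK}
 \la v(0),F\ra=\theta_1\E\int_0^\infty e^{-\lambda u-\sum_i\theta_i\ell_u(x_i)}F(\varphi_u)\,\dd\ell_u(0).
\end{equation}
By Lemma \ref{lem_gen}, for any $f$ of finite degree,
\begin{equation}\label{eq_weak}
 \la v,(\lambda-S-A)f\ra=\sum_i\la b_i,f(x_i)\ra,
\end{equation}
and, testing the equation of $v$ against $v$ itself,
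\begin{equation}\label{eq_energy}
 \lambda\|v\|^2+\gamma\|\nabla v\|^2+\sum_i\theta_i\|\1_{\{i=1\}}-v(x_i)\|^2\leq\En .
\end{equation}

\begin{proposition}\label{prop_eff}
Let $\Phi$ and $f$ have degree at most $n$. Then
\begin{gather}
 \Big|\la v,(\lambda+\sigma-A_+^\flat-A_-)\Phi\ra-\sum_i\la b_i,\Phi(x_i)\ra\Big|\leq C_n\sqrt{\En/\Gamma}\,\|\Phi\|_\sigma,\label{eq_eff}\\
 |\la v,f\ra|\leq C_n\sqrt\En\,\|f\|_* .\label{eq_apriori}
\end{gather}
If the chaos components of $\Phi$ all have the same parity, and $\Psi=\sum_mB^m\Phi$, then
\begin{equation}\label{eq_parity}
 |\la v,\sigma\Phi\ra|\leq C\sqrt{\Gamma\En}\,\|\nabla\Psi\|+C_n\sqrt{\En/\Gamma}\,\|\Phi\|_\sigma .
\end{equation}
\end{proposition}

\begin{proof}
We test \eqref{eq_weak} against $\Psi$, and then against half of its terms. We first check that $|\la b_i,h\ra|\leq C_n\sqrt{\Gamma\En}\|h\|$ for any $(n+1)$-sparse $h$ of finite degree. If $\theta_i\leq1$, this follows from \eqref{eq_energy}. Otherwise $k=1$ and $\theta_1>1$, so \eqref{eq_energy} gives $\|1-v(y)\|\leq C\sqrt\En$ for $|y|\leq1$. We then take $f=h\1_0$ in \eqref{eq_weak}. Since $\sum_x\E Af(x)=0$, we have $\la v,Af\ra=\la v-1,Af\ra$, and Lemma \ref{lem_sparse} gives the bound.

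We now take $f=\Psi$ in \eqref{eq_weak}. By \eqref{eq_dress}, the left-hand side of \eqref{eq_eff} is at most
\[
 \lambda|\la v,\Psi-\Phi\ra|+|\la v,\Xi\ra|+|\la v,(S-\Gamma\Delta)\Psi\ra|+\sum_i|\la b_i,\Psi(x_i)-\Phi(x_i)\ra| .
\]
By Lemma \ref{lem_sparse}, the third term is at most $C_n\|\nabla v\|\|\nabla\Psi\|$. So \eqref{eq_energy} and Proposition \ref{prop_dress} yield \eqref{eq_eff}.

For \eqref{eq_parity}, let $\Psi^0$ and $\Psi^1$ be the sums of the $B^m\Phi$ over even and odd $m$. They have opposite parities. The part of \eqref{eq_dress} with the parity of $\Phi$ reads $\sigma\Phi=-\Gamma\Delta\Psi^0-A\Psi^1+\Xi^0$, where $\Xi^0$ is a projection of $\Xi$. We express $\la v,A\Psi^1\ra$ with \eqref{eq_weak} and bound the errors as above. This gives
\[
 \la v,\sigma\Phi\ra=\Gamma\la\nabla v,\nabla\Psi^0-\nabla\Psi^1\ra+O_n(\sqrt{\En/\Gamma}\,\|\Phi\|_\sigma),
\]
which implies \eqref{eq_parity}. Hence $|\la v,\sigma\Phi\ra|\leq C_n\sqrt\En\|\Phi\|_\sigma$ for any $\Phi$ of degree at most $n$. Taking $\Phi=(\lambda+\sigma)^{-1}f$ and using $\lambda\|v\|^2\leq\En$, we get \eqref{eq_apriori}.
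\end{proof}

\section{Range and local time: proof of Theorem \ref{thm_order}}\label{sec_order}

In this section $\gamma$ is fixed, constants may depend on it, $k=1$ and $\theta=\theta_1$. We only need Proposition \ref{prop_eff} for deterministic $\Phi$. Let $\tau$ be an independent exponential time of rate $\lambda$. By Lemma \ref{lem_gen} and translation invariance, $\E v(x)=\E(1-e^{-\theta\ell_\tau(-x)})$. By duality, $\lambda\sum_x\E v(x)=\theta\E e^{-\theta\ell_\tau(0)}$. Hence
\begin{equation}\label{eq_range}
 \En=\theta\,\E e^{-\theta\ell_\tau(0)}=\lambda\,\E\sum_x(1-e^{-\theta\ell_\tau(x)}).
\end{equation}
We will also use $\|\1_0\|_*^2=\int\dd p/(\lambda+\sigma(p))\leq C\sqrt l$.

\emph{The order of $\En$.} Let $\Phi$ be deterministic, with $\hat\Phi$ proportional to $\omega^{-2}\1_{\{l/2\leq L<l\}}$ and $\Phi(0)=1$. Then $\|\nabla\Phi\|^2\leq C/l$ and $\la\Phi,(\lambda+\sigma)\Phi\ra\leq C/\sqrt l$. Moreover $A_-\Phi=0$, and $|J|\leq\omega(p)$ gives $\|A_+^\flat\Phi\|_*^2\leq\|\nabla\Phi\|^2\|\1_0\|_*^2\leq C/\sqrt l$. By \eqref{eq_eff} and \eqref{eq_apriori}, $\En=\la b_1,\Phi(0)\ra\leq C\sqrt\En\,l^{-1/4}$. So $\En\leq C/\sqrt l$, uniformly in $\theta$. Conversely, for $\theta=1$, \eqref{eq_apriori} gives $1-\En=\la v,\1_0\ra\leq C\sqrt\En\,l^{1/4}$, so $\En\geq c/\sqrt l$.

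\emph{The range.} Taking $\theta=1$ and $\theta\to\infty$ in \eqref{eq_range}, we find that $\E|R_\tau|$ has order $1/(\lambda\sqrt l)$. The function $t\mapsto\E|R_t|$ is non-decreasing, and it is subadditive because the field seen from the walker is stationary. With $\lambda=1/t$, this gives $e^{-1}\E|R_t|\leq\E|R_\tau|\leq2\E|R_t|$, and the first point follows.

\emph{Small local times.} Take $\lambda=(\log t)/t$ and $\theta=1/(a\sqrt{\log t})$. Then
\[
 \PP(\ell_t(0)\leq1/\theta)\leq\PP(\tau>t)+e\,\E e^{-\theta\ell_\tau(0)}\leq1/t+Ca .
\]

\emph{Large local times.} Choose $y$ with $|y|$ of order $t^2$. By Lemma \ref{lem_gen}, $\PP(y\in R_t)\leq C/t$. For $b>0$, we apply \eqref{eq_FK} with $\theta=1/b$ and $F=\1_{\{\varphi(0)-\varphi(y)\geq b/2\}}$, we use $v\leq1$ and we let $\lambda\to0$. If $\ell_t(0)\geq2b$, $y\notin R_t$ and $\varphi_0(0)-\varphi_0(y)\geq-b/2$, then $F(\varphi_u)=1$ while $\ell_u(0)$ increases from $b$ to $2b$. This event thus has probability at most $e^2\pi(F)$. The variance of $\varphi(0)-\varphi(y)$ is at most $C\log t$, so
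\[
 \PP(\ell_t(0)\geq2b)\leq C/t+(1+e^2)\exp(-cb^2/\log t).
\]
This ends the proof of Theorem \ref{thm_order}.

\section{The walk on a tree}\label{sec_tree}

The effective equation can only be tested against functions of bounded degree. We therefore construct a polynomial approximate solution of the corresponding equation on a tree (Section \ref{sec_poly}), and we compute its mean by the one-dimensional Ray-Knight method (Section \ref{sec_ident}). From now on we fix $\vartheta_1>0$ and $\vartheta_2,\dots,\vartheta_k\geq0$, on which constants may depend.

Let $\eps\in(0,1)$ be smaller than all the $\alpha_{ij}$, and let $\mathds{T}_\eps$ be the part of $\mathds{T}$ of height at least $\eps$. Its leaves are again denoted $1,\dots,k$. We subdivide it into edges $e$ of lengths $\delta_e\leq\delta$, the branch points being vertices. The lower and upper ends of $e$ are $e_-$ and $e_+$, and we set $D_e=\sqrt{\rho(e_-)}\geq\sqrt\eps$. Let $z_e$ be independent centered Gaussian variables with variances $\delta_e$, and let $\partial_e=\partial/\partial z_e$, $\partial_e^*=z_e/\delta_e-\partial_e$. If $U$ assigns a function of $z$ to each vertex, we set
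\begin{gather*}
 d_eU=U(e_-)-U(e_+),\qquad\bar U_e=\tfrac12(U(e_-)+U(e_+)),\qquad\tn U^2=\sum_e\|d_eU\|^2/\delta_e,\\
 \HH U=\sum_e\Big(\frac{D_e}{\delta_e}d_eU-\partial_e\bar U_e\Big)(\1_{e_-}-\1_{e_+})+\frac12\sum_e(\partial_e^*d_eU)(\1_{e_-}+\1_{e_+}).
\end{gather*}
We recall that $\sum_e\delta_e\|\partial_eF\|^2=m\|F\|^2$ for $F$ in the $m$-th chaos.

\subsection{Polynomial solutions}\label{sec_poly}

\begin{lemma}\label{lem_poly}
For any $n\geq1$ there exists $U$ of degree at most $n$, with $U(o)=0$, $\tn U\leq C_\eps$ and $\sum_i\vartheta_i\|U(i)\|^2\leq1/\vartheta_1$, so that
\begin{equation}\label{eq_poly}
 \HH U+\sum_i\vartheta_iU(i)\1_i=\1_1+\sum_er_e(\1_{e_-}-\1_{e_+})+g\1_o .
\end{equation}
Here $r_e$ and $g$ are polynomials of degree at most $n+1$, with $\sum_e\delta_e\|r_e\|^2\leq C_\eps/n$ and $\|g\|\leq C_{\eps,n}$.
\end{lemma}

\begin{proof}
This is the graded sector argument of \cite{SVY}. All functions in this proof vanish at $o$, and a subscript $m$ denotes the component in the $m$-th chaos. Since $\bar V_e$ is a sum of increments along a path of length at most $1$, with coefficients at most $1$, we have $\|\partial_e\bar V_e\|^2\leq\sum_{e'}\|\partial_ed_{e'}V\|^2/\delta_{e'}$. It follows that
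\begin{equation}\label{eq_sector}
 \la V_{m+1},\HH V'_m\ra=-\la V'_m,\HH V_{m+1}\ra,\qquad|\la V_{m+1},\HH V'_m\ra|\leq\sqrt{m+1}\,\tn{V_{m+1}}\tn{V'_m}.
\end{equation}
The part of $\HH$ which preserves the degree has quadratic form $\sum_eD_e\|d_eV\|^2/\delta_e\geq\sqrt\eps\tn V^2$. So there is a unique $U'$ of degree at most $n+1$ such that
\[
 \la V,\HH U'\ra+\sum_i\vartheta_i\la V(i),U'(i)\ra=\E V(1)
\]
for all $V$ of degree at most $n+1$. The choice $V=U'$ gives $\sqrt\eps\tn{U'}^2+\sum_i\vartheta_i\|U'(i)\|^2\leq1/\vartheta_1$. The choice $V=\sum_mmU'_m$ and \eqref{eq_sector} give
\[
 \sqrt\eps\sum_mm\tn{U'_m}^2\leq\sum_m\sqrt{m+1}\,\tn{U'_{m+1}}\tn{U'_m},
\]
hence $\sum_mm\tn{U'_m}^2\leq C_\eps$. We can thus choose $1\leq m\leq n$ with $(m+1)(\tn{U'_m}^2+\tn{U'_{m+1}}^2)\leq C_\eps/n$. We set $U=U'_0+\dots+U'_m$. For any polynomial $V$,
\[
 \la V,\HH U\ra+\sum_i\vartheta_i\la V(i),U(i)\ra-\E V(1)=\la V_{m+1},\HH U'_m\ra-\la V_m,\HH U'_{m+1}\ra,
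\]
which is at most $C_\eps n^{-1/2}\tn V$ in absolute value. The Riesz representation theorem provides the $r_e$. Summing \eqref{eq_poly} over the vertices gives $g=\sum_e\partial_e^*d_eU+\sum_i\vartheta_iU(i)-1$, and by duality the first sum has norm at most $\sqrt{n+1}\,\tn U$.
\end{proof}

\subsection{Identification of the mean}\label{sec_ident}

We denote
\[
 F(a)=\E_a\big[e^{-\sum_{i\geq2}\vartheta_iY(i)};Y(o)=0\big],\qquad Q=\int_0^\infty e^{-\vartheta_1a}F(a)\dd a .
\]
We define $F_\eps$ and $Q_\eps$ in the same way, for the line on $\mathds{T}_\eps$ started from its leaf $1$.

\begin{proposition}\label{prop_tree}
The function $U$ of Lemma \ref{lem_poly} satisfies $\limsup_{\delta\to0}|\E U(1)-Q_\eps|\leq C_\eps/\sqrt n$. Moreover $Q_\eps\to Q$ as $\eps\to0$, and $F$ is continuous on $(0,+\infty)$.
\end{proposition}

\begin{proof}
The operator $-\HH$ is close to the generator of a self-avoiding walk on the tree, whose local times form a Markov chain. This walk starts from the leaf $1$. The variable $z_e$ increases at unit speed while the walk is at $e_-$, and decreases at unit speed while it is at $e_+$. The walk jumps from $e_-$ to $e_+$ at rate $(D_e+(z_e)_+)/\delta_e$, and back at rate $(D_e+(z_e)_-)/\delta_e$. On polynomials its generator $\G'$ satisfies
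\[
 \la V,-\G'U\ra=\la V,\HH U\ra+\sum_e\frac{\E[|z_e|\,d_eV\,d_eU]}{2\delta_e},
\]
and the proof of Lemma \ref{lem_gen} applies to it.

\emph{Comparison with the walk.} For $\vartheta'>0$, let $u=(\sum_i\vartheta_i\1_i+\vartheta'\1_o-\G'^*)^{-1}\1_1$, defined by the Feynman-Kac formula. Then $0\leq u\leq1/\vartheta_1$, and $\sqrt\eps\tn u^2+\vartheta'\|u(o)\|^2\leq1/\vartheta_1$. We test the equation of $u$ against $U$, using \eqref{eq_poly} and $\|z_ed_eU\|\leq C_n\sqrt\delta\|d_eU\|$. This gives
\begin{equation}\label{eq_compare}
 |\E U(1)-\E u(1)|\leq C_\eps/\sqrt n+C_{\eps,n}\big(1/\sqrt{\vartheta'}+\sqrt\delta\big).
\end{equation}
Let $Y_a^\delta$ be the local time of the walk when it has spent time $a$ at the leaf $1$. Then
\begin{equation}\label{eq_u}
 \E u(1)=\int_0^\infty\E\exp\Big(-\sum_i\vartheta_iY_a^\delta(i)-\vartheta'Y_a^\delta(o)\Big)\dd a .
\end{equation}

\emph{The local times.} We follow \cite{TVe}. Orient an edge $e$ away from the leaf $1$, and observe the walk only while it is at an end of $e$. Let $\iota=1$ at the near end and $\iota=-1$ at the far end, and let $z=\pm z_e$, with the sign for which $\dot z=\iota$. On a tree, the walk always comes back to $e$ through the end from which it left. So $(z,\iota)$ is a Markov process, in which $\iota$ flips at rate $(D_e+(\iota z)_+)/\delta_e$, and the walk can be built from independent such processes, one for each edge.

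Let $\zeta(a)$ be the value of $z$ when the time spent at the near end is $a$. If $Y^\delta$ equals $a$ at the near end, it equals $a+\zeta(0)-\zeta(a)$ at the far end. Hence $Y^\delta$ is a Markov chain indexed by the tree. The product of $\mathcal{N}(0,\delta_e)$ and the uniform law is invariant for $(z,\iota)$, so the time-changed process $\zeta$ is stationary with law $\mathcal{N}(0,\delta_e)$. The increments of $Y^\delta$ are therefore centered, with fourth moment $O(\delta_e^2)$.

To find their variance, note that the generator of $(z,\iota)$ maps $z+(\delta_e\iota-z_-^2)/(2D_e)$ to $-z\1_{\{\iota=1\}}/D_e$. The associated martingale has bounded jumps, and the mean number of flips before the near end has received time $a$ is finite. By optional stopping, $\zeta(a)-\zeta(a)_-^2/(2D_e)+\int_0^a\zeta/D_e$ is a square integrable martingale. So $\kappa(a)=\E[\zeta(0)\zeta(a)]$ satisfies $\kappa(a)=\delta_e-\int_0^a\kappa/D_e+O_\eps(\delta_e^{3/2})$. Solving this equation gives, uniformly in $a$,
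\[
 \E(\zeta(0)-\zeta(a))^2=2\delta_e(1-e^{-a/D_e})+O_\eps(\delta_e^{3/2}).
\]
By the diffusion approximation theorem \cite[Theorem 7.4.1]{EK}, applied on each branch in turn, $Y_a^\delta$ converges in law to the line on $\mathds{T}_\eps$ as $\delta\to0$. So \eqref{eq_u} tends to $Q_\eps$ when $\delta\to0$ and then $\vartheta'\to\infty$. With \eqref{eq_compare}, this proves the first claim.

\emph{Removal of $\eps$.} The increment of $Y$ along a segment of length $\eps$ has variance at most $2\eps$, and $F_\eps$ is non-increasing with values in $[0,1]$. The Markov property then gives
\[
 F_\eps(a+\eps^{1/3})-C\eps^{1/3}\leq F(a)\leq F_\eps((a-\eps^{1/3})_+)+C\eps^{1/3},
\]
so $Q_\eps\to Q$. Finally, \eqref{eq_sde} is non-degenerate near any $a>0$. Two independent lines started from $a$ and $a'$ thus meet before any fixed positive height with probability tending to $1$ as $a'\to a$. Hence $F$ is continuous.
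\end{proof}

\section{From the tree to the plane: proof of Theorem \ref{thm_RK}}\label{sec_RK}

We now turn the function $U$ of Lemma \ref{lem_poly} into a planar test function (Section \ref{sec_embed}). We then improve \eqref{eq_apriori} for functions of this type (Section \ref{sec_free}), and conclude in Section \ref{sec_end}.

We work under the assumptions of Theorem \ref{thm_RK}. We take $\lambda=\lambda_t$ with $\log(1/\lambda)\sim\log t$, and $\theta_i=\vartheta_i/\sqrt{l_t}$. Thus $l\sim l_t$, $\Gamma\to\infty$, $\Gamma^2=o(l)$ and $\En\leq\theta_1\leq C/\sqrt l$. The notation $o(\cdot)$ refers to $t\to\infty$ with $\eps$, $n$ and the subdivision fixed.

\subsection{Embedding the tree}\label{sec_embed}

Let $\eta$ be smooth and non-increasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,+\infty)$. Let $m_{x,\rho}$ have Fourier transform $e^{-ip\cdot x}\eta(|p|\lambda^{-\rho/2})$. It is a bump of mass $1$ and width $\lambda^{-\rho/2}$ around $x$. For each vertex $\xi$ we choose a leaf $i$ below $\xi$, and set $x_\xi=x_i$ and $m_\xi=m_{x_\xi,\rho(\xi)}$. For each edge we set $x_e=x_{e_-}$ and $m_e^\pm=m_{x_e,\rho(e_\pm)}$. Then $m_e^-=m_{e_-}$. Since $|x_e-x_{e_+}|\leq\lambda^{-\rho(e_+)/2-o(1)}$, we also have
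\begin{equation}\label{eq_center}
 \|m_e^+-m_{e_+}\|_*=o(l^{1/4}).
\end{equation}
We define
\[
 h_e=\omega^{-2}(m_e^--m_e^+),\qquad\psi_e=\frac{h_e}{\delta_el},\qquad Z_e=\frac1{\sqrt l}\sum_x\varphi(x)(m_e^-(x)-m_e^+(x)).
\]
We call \emph{band of $e$} the set $\{\lambda^{\rho(e_+)/2}/400\leq|p|\leq4\lambda^{\rho(e_-)/2}\}$. For large $t$, a frequency belongs to at most $2k$ bands, and $D(p)\geq\sqrt{\eps l}/2$ whenever $|p|\leq4\lambda^{\eps/2}$.

Split $h_e$ smoothly into dyadic frequencies $\kappa$. The piece at frequency $\kappa$ is $O((1+\kappa|x-x_e|)^{-3})$, and its gradient satisfies the same bound multiplied by $\kappa$. Summing these bounds, we see that up to a uniform error $o(1)$, $\psi_e$ equals $1$ for $|x-x_e|\leq\lambda^{-\rho(e_-)/2}$, equals $0$ for $|x-x_e|\geq\lambda^{-\rho(e_+)/2}$, and is affine in $\log|x-x_e|$ in between. We also have $\|\nabla h_e\|^2=\delta_el+O(1)$. If $\nu\to0$ slowly enough, the annuli
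\[
 \mathcal{A}_e=\{\lambda^{-\rho(e_-)/2-\nu}\leq|x-x_e|\leq\lambda^{-\rho(e_+)/2+\nu}\}
\]
are disjoint, and $\mathcal{A}_e$ carries all but $o(l)$ of $\|\nabla h_e\|^2$. On $\mathcal{A}_e$, for $e'\neq e$, $\psi_{e'}$ is $1+o(1)$ if $e'$ is above $e$, and $o(1)$ otherwise.

In particular $\E Z_eZ_{e'}=\la\nabla h_e,\nabla h_{e'}\ra/l\to\delta_e\1_{\{e=e'\}}$. From now on polynomials in $z$ are evaluated at $Z$, which changes their moments by $o(1)$. We set
\[
 \Phi=\sum_e(d_eU)\psi_e .
\]
Then $\|\Phi(x_i)-U(i)\|=o(1)$, and $l^{1/4}\|\Phi\|_\sigma$ stays bounded as $t\to\infty$.

\begin{lemma}\label{lem_embed}
$\displaystyle\Big\|\sqrt l\,(\lambda+\sigma-A_+^\flat-A_-)\Phi-\sum_\xi\HH U(\xi)m_\xi\Big\|_*\leq(C_{\eps,n}\sqrt\delta+o(1))\,l^{1/4}$.
\end{lemma}

\begin{proof}
The operators $\sigma$, $A_-$ and $A_+^\flat$ produce the three terms of $\HH$, and each error is controlled by $\sum_e\|d_eU\|^2\leq C_\eps\delta$. By \eqref{eq_center}, we may replace $m_{e_\pm}$ by $m_e^\pm$ in the contribution of $e$ to $\HH U$. The term $\lambda\Phi$ is negligible, since $l\|\lambda\Phi\|_*^2\leq l\lambda\|\Phi\|^2=o(1)$.

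\emph{The diffusive term.} We have $\sqrt l\,\sigma\psi_e=\delta_e^{-1}(D/\sqrt l)(m_e^--m_e^+)$. On the band of $e$, $|D(p)/\sqrt l-D_e|\leq C_\eps\delta_e+o(1)$. Moreover
\begin{equation}\label{eq_band}
 \int_{\text{band of }e}\frac{\dd p}{\lambda+\sigma(p)}\leq C_\eps\delta_e\sqrt l .
\end{equation}
So $\sqrt l\,\sigma\Phi$ equals $\sum_eD_e\delta_e^{-1}d_eU\,(m_e^--m_e^+)$, up to an error of the required size.

\emph{The annihilation term.} For a polynomial $P$, we have $a_{xy}P(Z)=l^{-1/2}\sum_e(h_e(x)-h_e(y))\partial_eP(Z)$. Also $-\Delta h_e=m_e^--m_e^+$. Therefore $\sqrt lA_-\Phi-\sum_e\partial_e\bar U_e(m_e^--m_e^+)$ is the divergence of the flow
\[
 j(x,y)=\sum_e(h_e(x)-h_e(y))\,\partial_e\Big(\frac{\Phi(x)+\Phi(y)}2-\bar U_e\Big).
\]
On $\mathcal{A}_e$ we have $\Phi-\bar U_e=(\psi_e-\frac12)d_eU$, up to a polynomial with coefficients $o(1)$. Hence
\[
 \|j\|^2\leq C\sum_e\delta_el\|\partial_ed_eU\|^2+o(l)\leq Cnl\sum_e\|d_eU\|^2+o(l).
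\]
The frequencies of $j$ are at most $4\lambda^{\eps/2}$, so its divergence has $\|\cdot\|_*^2\leq C_\eps\|j\|^2/\sqrt l$, as required.

\emph{The resonant term.} Writing $\diamond$ for the Wick product, $A_+^\flat\Phi=\sum_ed_eU\diamond A_+^\flat\psi_e$. We compare $A_+^\flat\psi_e$ with $-Z_e(m_e^-+m_e^+)/(2\delta_e\sqrt l)$. Translating $x_e$ to $0$, their difference has the kernel
\[
 E_e(p;q)=J^\flat(q,p-q)\hat\psi_e(p-q)+\omega(q)\hat\psi_e(q)\frac{\hat m_e^-(p)+\hat m_e^+(p)}2 .
\]
It vanishes unless $q$ is in the band of $e$ and $|p|\leq2\lambda^{\rho(e_-)/2}$, and it is bounded by $C/(\delta_el|q|)$.

If $|p|\leq\lambda^{\rho(e_+)/2}/400$, then $\hat m_e^\pm(p)=1$ and $J^\flat(q,p-q)=-\omega(q)+O(|p|)$ on the support, so $|E_e|\leq C|p|/(\delta_el|q|^2)$. This part has $\|\cdot\|_*^2=o(1/l)$. In the remaining part $p$ is in the band of $e$, and \eqref{eq_band} gives $\|\cdot\|_*^2\leq C_\eps/\sqrt l$. A Wick product with a first chaos variable costs at most a factor $\sqrt{n+1}$, and the bands have bounded overlap. The total error in $\sqrt lA_+^\flat\Phi$ thus has
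\[
 \|\cdot\|_*^2\leq C_\eps(n+1)\sqrt l\sum_e\|d_eU\|^2+o(\sqrt l).
\]
Finally $d_eU\diamond Z_e=\delta_e\partial_e^*d_eU+o(1)$ in $L^2$, and $\|m_e^\pm\|_*\leq Cl^{1/4}$. So $-\sqrt lA_+^\flat\Phi$ gives the last term of $\HH$.
\end{proof}

\subsection{A bound independent of the degree}\label{sec_free}

The remainder in \eqref{eq_poly} is small only when $n$ is large, so the constant $C_n$ of \eqref{eq_apriori} is too big to handle it. The next lemma removes this dependence.

\begin{lemma}\label{lem_free}
Let $P_j$ be finitely many fixed polynomials. Let $f_j$ be deterministic functions, with frequencies in $\{|p|\geq\sqrt\lambda\}$, so that $l^{-1/4}\|f_j\|_*$ stays bounded. Then $f=\sum_jP_j(Z)f_j$ satisfies $|\la v,f\ra|\leq Cl^{-1/4}\|f\|_*+o(1)$, where $C$ does not depend on the $P_j$, on $\eps$ or on the subdivision.
\end{lemma}

\begin{proof}
The idea is that the frequencies added by $B$ are almost orthogonal to the $Z_e$. Treating even and odd parts separately, we may assume the $P_j$ have the same parity. Let $\Phi_j=\sigma^{-1}f_j$ and $\Psi_j=\sum_mB^m\Phi_j$. We apply \eqref{eq_parity} to $\Phi'=\sum_jP_j(Z)\Phi_j$, for which $\|\Phi'\|_\sigma\leq C\|f\|_*$ and $\Psi'=\sum_jP_j(Z)\diamond\Psi_j$. The last term of \eqref{eq_parity} is $o(1)$, so it is enough to prove
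\begin{equation}\label{eq_free}
 \Gamma\|\nabla\Psi'\|^2\leq2\|\Phi'\|_\sigma^2+o(\sqrt l).
\end{equation}

Let $a_e^*$ and $a_e$ be the creation and annihilation operators of $Z_e$. Wick multiplication by $P_j(Z)$ is a polynomial in the $a_e^*$ with bounded coefficients. We expand $\|\nabla\Psi'\|^2$ and put the operators in normal order. The terms with no operator left add up to
\[
 \sum_{j,j'}\la P_j(Z),P_{j'}(Z)\ra\la\nabla\Psi_j,\nabla\Psi_{j'}\ra\leq2\|\Phi'\|_\sigma^2/\Gamma,
\]
by the last claim of Proposition \ref{prop_dress}. There is a bounded number of other terms. They are bounded multiples of $\la\mathbf{a}\nabla\Psi_j,\mathbf{a}'\nabla\Psi_{j'}\ra$, where $\mathbf{a},\mathbf{a}'$ are products of operators $a_e$, not both empty.

Let $\mathbf{a}$ have $r\geq1$ factors. Then $\mathbf{a}\nabla B^m\Phi_j$ is a sum of at most $m^r$ terms, in which $r$ of the variables $q_i$ are integrated against kernels of the $Z_e$. These kernels have bounded $L^2$ norms, and are $O(1/(\sqrt l\,|q|))$. If $i$ is the largest integrated index, then $p_i=p_m-q_m-\dots-q_{i+1}$ is fixed. So $q_i$ is confined to two dyadic shells, on which the kernels have norm $O(l^{-1/2})$. The remaining variables have increasing norms. By the Cauchy-Schwarz inequality and \eqref{eq_overlap},
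\[
 \|\mathbf{a}\nabla B^m\Phi_j\|\leq C_rm^rl^{-1/2}\|\nabla B^m\Phi_j\| .
\]
In addition, $\omega(p+q)^2K(q,p)^2\leq C\omega(p)^2/(D(q)^2|q|^2)$ and the $|q_i|\geq\sqrt\lambda$ are ordered. This gives $\|\nabla B^m\Phi_j\|^2\leq\|\nabla\Phi_j\|^2(C\log l)^m/m!$, so the terms with $m>(\log l)^2$ are negligible. We obtain $\Gamma\|\mathbf{a}\nabla\Psi_j\|^2=o(\|\Phi_j\|_\sigma^2)=o(\sqrt l)$, which proves \eqref{eq_free}.
\end{proof}

\subsection{End of the proof}\label{sec_end}

We multiply \eqref{eq_eff} by $\sqrt l$. Its right-hand side becomes $o(1)$, because $\Gamma\to\infty$. By Lemma \ref{lem_embed} and \eqref{eq_apriori},
\[
 \vartheta_1\E U(1)-\sum_i\vartheta_i\la v(x_i),U(i)\ra=\Big\la v,\sum_\xi\HH U(\xi)m_\xi\Big\ra+O_{\eps,n}(\sqrt\delta)+o(1).
\]
Substituting \eqref{eq_poly} and using \eqref{eq_center}, we get
\[
 \vartheta_1\E U(1)-\E v(0)=\la v,f'\ra+\la v,f''\ra+\la v,g\,m_o\ra+O_{\eps,n}(\sqrt\delta)+o(1),
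\]
where
\[
 f'=\sum_i(\1_{\{i=1\}}-\vartheta_iU(i))(m_i-\1_{x_i}),\qquad f''=\sum_er_e(m_e^--m_e^+).
\]
The frequencies of $m_i-\1_{x_i}$ satisfy $L(p)\leq\eps l$, so Lemma \ref{lem_poly} gives $\|f'\|_*^2\leq C\sqrt{\eps l}$. By \eqref{eq_band} and Lemma \ref{lem_poly}, $\|f''\|_*^2\leq C_\eps\sqrt l/n$. We apply Lemma \ref{lem_free} to these two terms. Since $\|m_o\|_*\leq C$, the third term is $o(1)$ by \eqref{eq_apriori}. Therefore
\[
 \limsup_{t\to\infty}|\E v(0)-\vartheta_1\E U(1)|\leq C\eps^{1/4}+C_\eps/\sqrt n+C_{\eps,n}\sqrt\delta .
\]
We let $\delta\to0$, then $n\to\infty$, then $\eps\to0$. By Proposition \ref{prop_tree}, $\E v(0)\to\vartheta_1Q$. In view of \eqref{eq_FK}, this means
\[
 \int_0^\infty e^{-\vartheta_1a}\,\E\Big[e^{-\lambda T_a}\exp\Big(-\sum_{i\geq2}\vartheta_i\ell_{T_a}(x_i)/\sqrt{l_t}\Big)\Big]\dd a\longrightarrow Q .
\]
For $\lambda=(\log t)/t$ we have $e^{-\lambda T_a}\leq\1_{\{T_a\leq t\}}+1/t$. For $\lambda=1/(t\log t)$ we have $e^{-\lambda T_a}\geq e^{-1/\log t}\1_{\{T_a\leq t\}}$. Both choices are allowed, so the functions
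\[
 F^{(t)}(a)=\E\Big[\exp\Big(-\sum_{i\geq2}\vartheta_i\ell_{T_a}(x_i)/\sqrt{l_t}\Big);\,T_a\leq t\Big]
\]
have Laplace transforms converging to that of $F$, at every $\vartheta_1>0$. They are non-increasing with values in $[0,1]$, and $F$ is continuous. By Helly's theorem, $F^{(t)}(a)\to F(a)$ for every $a>0$. This holds for all $\vartheta_2,\dots,\vartheta_k\geq0$, and $\ell_{T_a}(0)=a\sqrt{l_t}$ when $T_a\leq t$. The continuity theorem for Laplace transforms now yields Theorem \ref{thm_RK}.

\end{document}
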